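\documentclass{amsart}
\usepackage{amssymb,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newcommand{\Real}{\mathbb{R}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\Ham}{\mathcal{H}}
\newcommand{\epsi}{\varepsilon}
\newcommand{\dott}{\,\cdot\,}
\newcommand{\norm}[1]{\left\Vert#1\right\Vert}
\newcommand{\abs}[1]{\left\vert#1\right\vert}
\DeclareMathOperator{\id}{Id}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Soliton resolution for the generalized rod equation]{Soliton resolution and wave breaking for the generalized hyperelastic-rod equation on the line}
\author{Claude}
\date{Autonomous unpublished manuscript}

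\begin{abstract}
We study the large-time behavior of conservative solutions of the equation
$u_t-u_{xxt}+f(u)_x-f(u)_{xxx}+(g(u)+\frac12f''(u)u_x^2)_x=0$, where $f''$ does not vanish. It has peakons of all heights precisely when $g=uf'-f+\frac12u^2f''$. For every such equation we prove soliton resolution: each solution of finite energy splits into peakons and a remainder that tends to zero uniformly, and in $H^1$ outside a region $\abs{x}=o(t)$. The function $f$ is arbitrary, and no integrability is used. For the hyperelastic-rod equation with parameter $1<\gamma\le4$, which has no peakons, we show that every nonzero smooth solution of finite energy breaks down in finite time.
\end{abstract}
\maketitle

\section{Introduction}

The generalized hyperelastic-rod equation \cite{HRrod},
\begin{equation}\label{eq:gen}
u_t-u_{xxt}+f(u)_x-f(u)_{xxx}+\big(g(u)+\tfrac12f''(u)u_x^2\big)_x=0,
\end{equation}
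contains two much studied models. The choice $f=\frac12u^2$, $g=u^2$ gives the Camassa--Holm (CH) equation \cite{CH}. The choice $f=\frac\gamma2u^2$, $g=\frac{3-\gamma}2u^2$ gives Dai's equation for waves in a compressible rod \cite{Dai,DH},
\begin{equation}\label{eq:rod}
u_t-u_{xxt}+3uu_x=\gamma(2u_xu_{xx}+uu_{xxx}).
\end{equation}
Throughout, $f$ and $g$ are smooth and $f''$ does not vanish. After a reflection and a Galilean change of frame we may assume that
\begin{equation}\label{eq:f}
f''>0,\qquad f(0)=f'(0)=g(0)=0.
\end{equation}

Smooth solutions conserve the energy $\int(u^2+u_x^2)\,dx$, but their slope may become infinite in finite time \cite{CE}. They can be continued as conservative solutions, whose state is a pair $(u,\mu)$ with $\mu$ the energy measure \cite{BC,HR,HRrod}. Grunert, Holden, and Raynaud \cite{GHR} constructed a metric for which the resulting semigroup is Lipschitz continuous, both for the CH equation and for \eqref{eq:gen}. Their estimate concerns bounded time intervals. Here we ask what the solutions do as $t\to\infty$.

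The natural candidates for the final states are the peakons $ae^{-\abs{x-ct}}$. If a peakon is inserted in \eqref{eq:gen}, then away from the crest the equation reduces to
\begin{equation}\label{eq:g}
g(u)=uf'(u)-f(u)+\tfrac12u^2f''(u).
\end{equation}
Conversely, under \eqref{eq:g} there is a peakon of every height $a$, with speed $c=f'(a)$. Thus the equations with peakons form a family parametrized by an arbitrary convex function. Its quadratic member is the CH equation. The power laws $f'(u)=u^p$ were considered in \cite{HK,ARGB}, see Remark~\ref{rem:deg}.

For the CH equation, McKean \cite{McK} conjectured that solutions split into trains of peakons. This is known for multipeakons \cite{BSS}, and Eckhardt and Teschl \cite{ET} proved it when the momentum $m=u-u_{xx}$ is a finite measure. Both results rest on inverse spectral theory, which was extended to conservative solutions with decay assumptions in \cite{Eck,EK}. The peakons are orbitally stable \cite{CS}, also beyond wave breaking \cite{GLW}, and Molinet \cite{Mol,Mol2} proved their asymptotic stability under sign conditions on $m$. For the smooth solitons of the CH equation with linear dispersion, see \cite{CLLW}.

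These methods are not available for the other members of the family. No Lax pair is known for them, and the momentum satisfies
\begin{equation*}
m_t+f'(u)m_x+2f''(u)u_xm=\tfrac12f'''(u)u_x(u_x^2-u^2).
\end{equation*}
The source term destroys the transport of the sign of $m$. It also creates momentum between two crests, so that sums of peakons are no longer solutions. Without integrability, soliton resolution for arbitrary data is known for few equations. Notable examples are the radial energy-critical wave equation \cite{DKM} and equivariant wave maps \cite{JL}.

Our aim is to prove it for every equation satisfying \eqref{eq:f} and \eqref{eq:g}. We show in Theorem~\ref{th:main} that each conservative solution of finite energy can be written as
\begin{equation}\label{eq:res}
u(t,x)=\sum_{j\le N(t)}a_je^{-\abs{x-x_j(t)}}+r(t,x),\qquad \frac{x_j(t)}{t}\to f'(a_j),
\end{equation}
where the crests $x_j(t)$ move apart and
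\begin{equation}\label{eq:res2}
\lim_{t\to\infty}\big(\norm{r(t)}_{L^\infty(\Real)}+\norm{r(t)}_{H^1(\abs x>\epsi t)}\big)=0\quad\text{for every }\epsi>0.
\end{equation}
There is no condition on the size, sign, smoothness, or decay of the data, and the solution may break any number of times.

Let us describe the argument. We label a point $x$ by the amount $s$ of energy to its left and write $\U(t,s)=u(t,x)$. The label ranges over a fixed compact interval, and the functions $\U(t,\dott)$ are equicontinuous. The main observation is that in these coordinates
\begin{equation}\label{eq:gas}
f'(\U)_t+\big(\tfrac14\kappa^+\kappa^-\big)_s=0.
\end{equation}
Here $\kappa^+\ge0$ is a weighted average of $(u+u_x)^2$ to the right of $x$, and $\kappa^-\ge0$ is a weighted average of $(u-u_x)^2$ to the left of $x$. This is the momentum equation of a gas with \textit{nonnegative pressure}. Hence $\int_s f'(\U)$, taken over the labels larger than $s$, increases with time for every $s$, and $\U(t,\dott)$ converges. The pressure must vanish in the limit, which forces each nonzero part of the limit to be a peakon.

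Completing squares with $u\pm u_x$ goes back to \cite{CE,CS}, and the same squares appear in the spectral theory of \cite{EK}. The monotone quantities obtained from \eqref{eq:gas} are of interaction Morawetz type \cite{CKSTT}. A related inequality for the defocusing generalized KdV equation is due to Tao \cite{Tao}.

Equation \eqref{eq:rod} satisfies \eqref{eq:g} only for $\gamma=1$. It has smooth solitary waves for $\gamma<1$ \cite{DH,CSrod}, whereas for $\gamma=3$ all nonzero solutions break down \cite{CSrod}. For $1\le\gamma\le4$, Brandolese \cite{Bra} proved breakdown whenever the slope is sufficiently negative at one point. In the last section we show that for $1<\gamma\le4$ no condition on the data is needed. The proof again starts from a factorization of the flux of the Hamiltonian density.

We do not decide whether the remainder in \eqref{eq:res} can retain energy in the region $\abs x=o(t)$, nor do we treat \eqref{eq:rod} for $\gamma>4$.

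\section{Conservative solutions in Lagrangian coordinates}\label{sec:lag}

We first recall the construction of \cite{HRrod}, see also \cite[Section 2]{GHR}. Equation \eqref{eq:gen} is equivalent to
\begin{equation}\label{eq:weak}
u_t+f(u)_x+P_x=0,\qquad P-P_{xx}=g(u)+\tfrac12f''(u)u_x^2.
\end{equation}
The Lagrangian variables are the characteristics $y$, with $y_t=f'(u(t,y))$, the velocity $U=u(t,y)$, and the energy $H$ to the left of $y$. They satisfy
\begin{equation}\label{eq:sys}
y_t=f'(U),\qquad U_t=-Q,\qquad H_t=G(U)-2PU,
\end{equation}
where $G(v)=\int_0^v(2g(z)+f''(z)z^2)\,dz$, and $P$ and $Q$ are determined by
\begin{equation}\label{eq:PQ}
\begin{aligned}
(P+Q)(\xi)&=\int_\xi^\infty e^{y(\xi)-y(\eta)}S(\eta)\,d\eta,\\
(P-Q)(\xi)&=\int_{-\infty}^\xi e^{y(\eta)-y(\xi)}S(\eta)\,d\eta,
\end{aligned}
\end{equation}
with $S=\big(g(U)-\frac12f''(U)U^2\big)y_\xi+\frac12f''(U)H_\xi$. Let $V$ be the space of bounded continuous functions with derivative in $L^2(\Real)$, and let $B=V\times H^1(\Real)\times V$.

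\begin{definition}
The set $\G$ consists of the triples $X=(y,U,H)$ such that $(y-\id,U,H)\in B\cap[W^{1,\infty}(\Real)]^3$, $H(-\infty)=0$, and, almost everywhere,
\begin{equation}\label{eq:con}
y_\xi\ge0,\quad H_\xi\ge0,\quad y_\xi+H_\xi>0,\quad y_\xi H_\xi=y_\xi^2U^2+U_\xi^2.
\end{equation}
The set $\D$ consists of the pairs $(u,\mu)$, where $u\in H^1(\Real)$ and $\mu$ is a finite positive measure with absolutely continuous part $(u^2+u_x^2)\,dx$. The map $M\colon\G\to\D$ is given by $u\circ y=U$ and $\mu=y_\#(H_\xi\,d\xi)$.
\end{definition}

\begin{theorem}[\cite{HRrod}]\label{th:HR}
Every $(u_0,\mu_0)\in\D$ equals $M(X_0)$ for some $X_0\in\G$. The system \eqref{eq:sys} has a unique solution with $X(0)=X_0$ and $(y-\id,U,H)\in C^1([0,\infty),B)$, and $X(t)\in\G$ for all $t$. The pair $(u,\mu)(t)=M(X(t))$ depends only on $(u_0,\mu_0)$, and $u$ is a weak solution of \eqref{eq:weak}.
\end{theorem}

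We call $(u,\mu)$ the conservative solution with data $(u_0,\mu_0)$. Its energy $E=\mu(t)(\Real)=H(t,\infty)$ is constant, and we assume $E>0$. From \eqref{eq:con} we get
\begin{equation}\label{eq:basic}
U^2y_\xi\le H_\xi,\qquad 2\abs{UU_\xi}\le H_\xi.
\end{equation}
In particular, $H+U^2$ and $H-U^2$ both increase from $0$ to $E$. Where $y_\xi>0$ we have $(H\pm U^2)_\xi=(Uy_\xi\pm U_\xi)^2/y_\xi$, so that for $\xi_1<\xi_2$
\begin{equation}\label{eq:squares}
\int_{y(\xi_1)}^{y(\xi_2)}(u\pm u_x)^2\,dx\le\big[H\pm U^2\big]_{\xi_1}^{\xi_2}.
\end{equation}

From now until the end of Section~\ref{sec:eul} we assume \eqref{eq:f} and \eqref{eq:g}.

\begin{definition}
For $X\in\G$ we set
\begin{align*}
k^+(\xi)&=\int_\xi^\infty e^{y(\xi)-y(\eta)}\big(f''(U)(H+U^2)_\xi\big)(\eta)\,d\eta,\\
k^-(\xi)&=\int_{-\infty}^\xi e^{y(\eta)-y(\xi)}\big(f''(U)(H-U^2)_\xi\big)(\eta)\,d\eta.
\end{align*}
\end{definition}

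These functions are nonnegative and tend to zero as $\xi\to\pm\infty$. With $W=\max_{v^2\le E}f''(v)$, Fubini's theorem gives
\begin{equation}\label{eq:kint}
\int_\Real k^\pm y_\xi\,d\xi=\int_\Real f''(U)(H\pm U^2)_\xi\,d\xi\le WE.
\end{equation}

\begin{lemma}
Every solution of \eqref{eq:sys} satisfies
\begin{equation}\label{eq:ksys}
U_t=\tfrac14(k^--k^+),\qquad H_t=-\tfrac12U(k^++k^-),
\end{equation}
and, for every $t$ and almost every $\xi$,
\begin{equation}\label{eq:key}
f'(U)_tH_\xi-f'(U)_\xi H_t=-\tfrac14(k^+k^-)_\xi.
\end{equation}
\end{lemma}

\begin{proof}
Let $\Lambda(v)=vf'(v)-f(v)$, so that $\Lambda'(v)=vf''(v)$. By \eqref{eq:g} we have $G(v)=2v\Lambda(v)$ and $S=\Lambda(U)y_\xi+\frac12f''(U)H_\xi$. Since $f''(U)(U^2)_\xi=2\Lambda(U)_\xi$, an integration by parts in the definition of $k^\pm$ and \eqref{eq:PQ} give
\begin{equation*}
k^\pm=2(P\pm Q)-2\Lambda(U).
\end{equation*}
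Hence $Q=\frac14(k^+-k^-)$ and $P=\Lambda(U)+\frac14(k^++k^-)$, which proves \eqref{eq:ksys}. Next,
\begin{equation*}
k^+_\xi=k^+y_\xi-f''(U)(H+U^2)_\xi,\qquad k^-_\xi=-k^-y_\xi+f''(U)(H-U^2)_\xi.
\end{equation*}
The terms with $y_\xi$ cancel in the derivative of the product, and we find
\begin{align*}
(k^+k^-)_\xi&=f''(U)\big((k^+-k^-)H_\xi-2(k^++k^-)UU_\xi\big)\\
&=-4f''(U)(U_tH_\xi-U_\xi H_t).\qedhere
\end{align*}
\end{proof}

\section{Convergence in energy coordinates}\label{sec:energy}

We now use the energy as a label. This removes the freedom of relabeling, and it brings waves that are far apart into one compact interval.

\begin{definition}
For $0<s<E$, let $\xi(t,s)$ be the smallest $\xi$ with $H(t,\xi)=s$. We denote by $Y(t,s)$, $\U(t,s)$, and $\kappa^\pm(t,s)$ the values of $y$, $U$, and $k^\pm$ at $(t,\xi(t,s))$, and we set $\U(t,0)=\U(t,E)=0$.
\end{definition}

If $H(t,\dott)$ is constant on an interval, then $U(t,\dott)$ vanishes there by \eqref{eq:con}. Hence $U=\U(t,H)$ everywhere. The function $Y(t,\dott)$ is nondecreasing and maps Lebesgue measure on $(0,E)$ to $\mu(t)$. By \eqref{eq:basic},
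\begin{equation}\label{eq:lip}
\U\abs{\U}\text{ and }\U^2\text{ are $1$-Lipschitz functions of }s,
\end{equation}
and, for $s<s'$,
\begin{equation}\label{eq:width}
Y(t,s')-Y(t,s)\le\frac{s'-s}{c^2}\qquad\text{if }\abs{\U(t,\dott)}\ge c>0\text{ on }[s,s'].
\end{equation}

The next lemma is the weak form of \eqref{eq:gas}.

\begin{lemma}\label{lem:mono}
For every $\theta\in C^2([0,E])$,
\begin{equation}\label{eq:mono}
\frac{d}{dt}\int_0^E\theta(s)f'(\U(t,s))\,ds=\frac14\int_0^E\theta'(s)\,\kappa^+\kappa^-(t,s)\,ds.
\end{equation}
\end{lemma}

\begin{proof}
The integral on the left equals $\int_\Real\theta(H)f'(U)H_\xi\,d\xi$. By Theorem~\ref{th:HR}, $f'(U)$ and $H_\xi$ are $C^1$ in time with values in $L^2$, and $\theta(H)$ is $C^1$ with values in $L^\infty$. We may therefore differentiate under the integral sign. Using $(\theta(H)H_\xi)_t=(\theta(H)H_t)_\xi$, an integration by parts, and \eqref{eq:key}, we obtain
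\begin{equation*}
\int_\Real\theta(H)\big(f'(U)_tH_\xi-f'(U)_\xi H_t\big)\,d\xi=-\frac14\int_\Real\theta(H)(k^+k^-)_\xi\,d\xi.
\end{equation*}
A second integration by parts gives \eqref{eq:mono}. The boundary terms vanish because $U$ and $k^\pm$ tend to zero at infinity.
\end{proof}

The choice $\theta=1$ shows that the Hamiltonian $\Ham(u,\mu)=\int_\Real f'(u)\,d\mu$ is conserved. Every nondecreasing $\theta$ gives a Lyapunov functional.

\begin{theorem}\label{th:conv}
As $t\to\infty$, $\U(t,\dott)$ converges uniformly on $[0,E]$ to a continuous function $\U_\infty$. On each component $(\alpha,\beta)$ of the open set $\{\U_\infty\ne0\}$,
\begin{equation}\label{eq:tent}
\U_\infty(s)^2=\min(s-\alpha,\beta-s).
\end{equation}
\end{theorem}

\begin{proof}
If $\theta'\ge0$, then $\int\theta f'(\U)\,ds$ is bounded and nondecreasing in $t$, so it converges. Every $\theta\in C^2([0,E])$ is a difference of two such functions. By \eqref{eq:lip} the family $\U(t,\dott)$ is relatively compact in $C([0,E])$, and we have just seen that $f'(\U)$ is the same for all its limit points as $t\to\infty$. Since $f'$ is strictly increasing, there is only one limit point $\U_\infty$.

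Taking $\theta(s)=s$ in \eqref{eq:mono}, we get $\int_0^\infty\int_0^E\kappa^+\kappa^-\,ds\,dt<\infty$. Hence there are times $t_n\to\infty$ with
\begin{equation}\label{eq:tn}
\int_0^E\kappa^+\kappa^-(t_n,s)\,ds\to0.
\end{equation}
Let $\alpha<\alpha'<\beta'<\beta$. For large $t$, the functions $\abs{\U}$ and $f''(\U)$ are bounded below on $[\alpha',\beta']$ by a positive constant independent of $t$. By \eqref{eq:width}, $Y(t,\beta')-Y(t,\alpha')$ stays bounded. Restricting the integrals that define $k^\pm$ to the labels in $[\alpha',\beta']$, we find $c>0$ such that, for $\alpha'\le s\le\beta'$,
\begin{align*}
\kappa^+(t,s)&\ge c\,\big[\sigma+\U(t,\sigma)^2\big]_{\sigma=s}^{\beta'}\ge0,\\
\kappa^-(t,s)&\ge c\,\big[\sigma-\U(t,\sigma)^2\big]_{\sigma=\alpha'}^{s}\ge0.
\end{align*}
The brackets converge uniformly, and by \eqref{eq:tn} the product of their limits is zero. Now let $\alpha'\to\alpha$ and $\beta'\to\beta$. Since $\U_\infty(\alpha)=\U_\infty(\beta)=0$, we obtain
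\begin{equation*}
\big(\beta-s-\U_\infty(s)^2\big)\big(s-\alpha-\U_\infty(s)^2\big)=0,\qquad\alpha<s<\beta.
\end{equation*}
Both factors are nonnegative by \eqref{eq:lip}, and \eqref{eq:tent} follows.
\end{proof}

\section{Back to Eulerian coordinates}\label{sec:eul}

For a component $(\alpha,\beta)$ of $\{\U_\infty\neq0\}$ we define the midpoint, the height, and the position by
\begin{equation*}
s_*=\tfrac12(\alpha+\beta),\qquad a=\U_\infty(s_*),\qquad x_*(t)=Y(t,s_*).
\end{equation*}
By \eqref{eq:tent} we have $\beta-\alpha=2a^2$, which is the energy of a peakon of height $a$.

\begin{lemma}\label{lem:local}
For every $R>0$, $u(t,x_*(t)+\dott)\to ae^{-\abs{\dott}}$ in $H^1(-R,R)$ as $t\to\infty$. Moreover, locally uniformly in $s\in(\alpha,\beta)$,
\begin{equation}\label{eq:Ya}
Y(t,s)-x_*(t)\to Y_a(s):=\sign(s-s_*)\log\frac{a}{\U_\infty(s)}.
\end{equation}
\end{lemma}

\begin{proof}
Fix $s\in(s_*,\beta)$ and let $I_t=[x_*(t),Y(t,s)]$. The function $\sigma+\U_\infty(\sigma)^2$ is constant on $[s_*,\beta]$, so \eqref{eq:squares} gives $\norm{u+u_x}_{L^2(I_t)}\to0$. Let $z(x)=u(t,x)-ae^{-(x-x_*(t))}$. Then $z+z_x=u+u_x$, and therefore
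\begin{equation*}
\int_{x_*(t)}^x(z^2+z_x^2)\,dx'+z(x)^2=\int_{x_*(t)}^x(u+u_x)^2\,dx'+z(x_*(t))^2,\qquad x\in I_t.
\end{equation*}
As $z(x_*(t))=\U(t,s_*)-a\to0$, we conclude that $z\to0$ uniformly and in $H^1$ on $I_t$. At the right end point this means that $ae^{-(Y(t,s)-x_*(t))}\to\U_\infty(s)$, which is \eqref{eq:Ya}. Since $Y_a(s)\to\infty$ as $s\to\beta$, we can choose $s$ so that $I_t$ eventually has length greater than $R$. To the left of $x_*(t)$ we argue in the same way with $u-u_x$. The convergence in \eqref{eq:Ya} is locally uniform because $Y(t,\dott)$ is monotone and $Y_a$ is continuous.
\end{proof}

\begin{lemma}\label{lem:speed}
If $s$ lies in a component of height $a$, then $Y(t,s)/t\to f'(a)$. If $\U_\infty$ vanishes in a neighborhood of $s\in(0,E)$, then $Y(t,s)/t\to0$.
\end{lemma}

\begin{proof}
For $\theta\in C_c^\infty(0,E)$ with $\theta\ge0$ and $\int\theta=1$, let
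\begin{equation*}
Z(t)=\int_0^E\theta(s)Y(t,s)\,ds=\int_\Real\theta(H)yH_\xi\,d\xi.
\end{equation*}
Locally in time, the last integrand is supported in a fixed compact set. Differentiating as in Lemma~\ref{lem:mono} and using \eqref{eq:ksys}, we get
\begin{equation}\label{eq:Z}
Z'(t)=\int_\Real\theta(H)\Big(f'(U)H_\xi+\tfrac12U(k^++k^-)y_\xi\Big)\,d\xi.
\end{equation}
If $\U_\infty=0$ on $\supp\theta$, then \eqref{eq:kint} and Theorem~\ref{th:conv} give $Z'(t)\to0$. Applying this with functions $\theta$ supported on either side of $s$, we obtain the second claim from the monotonicity of $Y(t,\dott)$.

For the first claim, take $\theta$ supported in $(s_*,\beta)$ and write $v=\U_\infty$. We claim that, uniformly on $\supp\theta$,
\begin{equation}\label{eq:klim}
\kappa^+(t,s)\to0,\qquad\kappa^-(t,s)\to4v(s)\big(f'(a)-f'(v(s))\big).
\end{equation}
Choose $[\alpha',\beta']\subset(\alpha,\beta)$ containing $s_*$ and $\supp\theta$. The labels outside $[\alpha',\beta']$ contribute to $\kappa^\pm(t,s)$ at most
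\begin{equation*}
WE\big(e^{Y(t,\alpha')-Y(t,s)}+e^{Y(t,s)-Y(t,\beta')}\big).
\end{equation*}
By \eqref{eq:Ya}, the limit of this expression is as small as we wish if $\alpha'$ and $\beta'$ are close to $\alpha$ and $\beta$. On $[\alpha',\beta']$ we integrate the uniformly convergent weights $e^{-\abs{Y(t,s)-Y(t,\sigma)}}f''(\U(t,\sigma))$ against the positive measures $d(\sigma\pm\U(t,\sigma)^2)$, whose distribution functions converge uniformly. The measure $d(\sigma+v^2)$ vanishes on $(s_*,\beta)$, so $\kappa^+\to0$. The measure $d(\sigma-v^2)$ vanishes on $(\alpha,s_*)$ and equals $2\,d\sigma=-4v\,dv$ on $(s_*,\beta)$. Hence
\begin{equation*}
\kappa^-(t,s)\to\int_{s_*}^s\frac{v(s)}{v(\sigma)}f''(v(\sigma))\,2\,d\sigma=4v(s)\big(f'(a)-f'(v(s))\big),
\end{equation*}
and \eqref{eq:klim} is proved.

Near $\supp\theta$, the measures $d_sY(t,s)$ converge weakly to $dY_a=ds/(2v^2)$. Thus \eqref{eq:Z} gives
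\begin{align*}
Z'(t)&=\int\theta f'(\U)\,ds+\frac12\int\theta\,\U(\kappa^++\kappa^-)\,d_sY\\
&\to\int\theta\big(f'(v)+f'(a)-f'(v)\big)\,ds=f'(a).
\end{align*}
By \eqref{eq:Ya}, $Y(t,s)-Z(t)$ stays bounded as $t\to\infty$ for every $s\in(\alpha,\beta)$, and the first claim follows.
\end{proof}

A priori, $\U_\infty$ could vanish on a complicated set of positive measure. The next lemma excludes this.

\begin{lemma}\label{lem:order}
There are $0\le s_-\le s_+\le E$ such that $\U_\infty=0$ on $[s_-,s_+]$, while, up to countable sets, $(0,s_-)$ is the union of the components of negative height and $(s_+,E)$ is the union of those of positive height.
\end{lemma}

\begin{proof}
Let $(\alpha,\beta)$ be a component of height $a>0$. Since $Y(t,\dott)$ is nondecreasing, Lemma~\ref{lem:speed} shows that every component to its right has height at least $a$. There are at most $E/(2a^2)$ such components. If we remove their closures from $(\beta,E)$, we are left with finitely many open intervals on which $\U_\infty=0$. A label in one of them would satisfy both $Y(t,s)=o(t)$ and $Y(t,s)\ge x_*(t)$, which is impossible. So nothing is left.

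Let $s_+$ be the infimum of the union of the components of positive height, with $s_+=E$ if there are none. Treating the negative heights in the same way gives $s_-$. Finally, $s_-\le s_+$ because the heights are ordered.
\end{proof}

We are ready for the main theorem. The Hamiltonian of a peakon of height $a$ is $\Ham_a=4\int_0^af'(v)v\,dv$.

\begin{theorem}\label{th:main}
Assume \eqref{eq:f} and \eqref{eq:g}, and let $(u,\mu)$ be the conservative solution with data $(u_0,\mu_0)\in\D$ and energy $E$. There are a finite, possibly empty, or infinite sequence of nonzero numbers $a_j$ with $\abs{a_1}\ge\abs{a_2}\ge\cdots$, functions $x_j(t)$, and a number $E_0\ge0$ such that the following holds as $t\to\infty$, where
\begin{equation*}
r_N(t,x)=u(t,x)-\sum_{j\le N}a_je^{-\abs{x-x_j(t)}}.
\end{equation*}
\begin{enumerate}[\upshape(i)]
\item We have $x_j(t)/t\to f'(a_j)$, and $\abs{x_j(t)-x_k(t)}\to\infty$ for $j\ne k$. Moreover, $u(t,x_j(t)+\dott)\to a_je^{-\abs{\dott}}$ in $H^1_{\rm loc}(\Real)$.
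\item For every $N$, $\norm{r_N(t)}_{L^\infty(\Real)}\to\abs{a_{N+1}}$, where $a_{N+1}=0$ if the sequence has at most $N$ terms.
\item The image of $\mu(t)$ under $x\mapsto x/t$ converges weakly to
\begin{equation*}
E_0\delta_0+\sum_j2a_j^2\,\delta_{f'(a_j)}.
\end{equation*}
\item If $\epsi>0$ and $\abs{f'(a_j)}<\epsi$ for all $j>N$, then $\norm{r_N(t)}_{H^1(\abs x>\epsi t)}\to0$.
\item We have $E=E_0+\sum_j2a_j^2$ and $\Ham(u_0,\mu_0)=\sum_j\Ham_{a_j}$. For every $x\in\Real$,
\begin{equation*}
\sum_{a_j>0}\Ham_{a_j}\ge\int_{(x,\infty)}f'(u_0)\,d\mu_0.
\end{equation*}
\end{enumerate}
In particular, \eqref{eq:res} and \eqref{eq:res2} hold for a suitable nondecreasing function $N(t)$.
\end{theorem}

\begin{proof}
Let $I_j$ be the components of $\{\U_\infty\ne0\}$, ordered by decreasing length, with heights $a_j$ and positions $x_j(t)$. Let $E_0=s_+-s_-$.

(i) This follows from Lemmas~\ref{lem:local} and~\ref{lem:speed}. The crests separate because $Y(t,\dott)$ is monotone and $Y_a$ in \eqref{eq:Ya} is unbounded at both ends of its interval.

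(ii) Fix $R>1$. On the set $\bigcup_{j\le N}\{\abs{x-x_j(t)}\le R\}$ we have $r_N\to0$ uniformly, by (i). Any other point is of the form $x=y(t,\xi)$, and $u(t,x)=\U(t,s)$ with $s=H(t,\xi)$. For large $t$, \eqref{eq:Ya} shows that $s$ belongs to none of the sets $\{\sigma\in I_j:\abs{Y_{a_j}(\sigma)}\le R-1\}$, $j\le N$. Hence
\begin{equation*}
\abs{\U_\infty(s)}\le\max\big(\abs{a_{N+1}},\abs{a_1}e^{1-R}\big).
\end{equation*}
The sum of the $N$ peakons is at most $N\abs{a_1}e^{-R}$ in modulus at such a point. Letting $t\to\infty$ and then $R\to\infty$, we get $\limsup\norm{r_N}_{L^\infty}\le\abs{a_{N+1}}$. If $a_{N+1}\neq0$, evaluation at $x_{N+1}(t)$ gives the reverse inequality for the lower limit.

(iii) The measure in question is the image of Lebesgue measure on $(0,E)$ under $Y(t,\dott)/t$. By Lemma~\ref{lem:speed}, this function tends to $f'(a_j)$ on $I_j$ and to $0$ on $(s_-,s_+)$. By Lemma~\ref{lem:order}, these sets cover almost all of $(0,E)$.

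(iv) After decreasing $\epsi$ slightly, we may assume that it differs from all the numbers $\abs{f'(a_j)}$. Let $\mathcal J$ be the set of indices with $\abs{f'(a_j)}>\epsi$, all of which are at most $N$. By (iii),
\begin{equation*}
\mu(t)(\{\abs x>\epsi t\})\to E_\epsi:=\sum_{j\in\mathcal J}2a_j^2.
\end{equation*}
For large $t$, the set $O_t=\bigcup_{j\in\mathcal J}\{\abs{x-x_j(t)}<R\}$ lies in $\{\abs x>\epsi t\}$. By (i), $\norm{r_N}_{H^1(O_t)}\to0$ and $\norm{u}_{H^1(O_t)}^2\to(1-e^{-2R})E_\epsi$. On the rest of $\{\abs x>\epsi t\}$, the squared $H^1$ norm of $u$ is therefore at most $e^{-2R}E_\epsi+o(1)$. The same bound holds there for the sum of the $N$ peakons. Now let $R\to\infty$.

(v) The first identity follows from Lemma~\ref{lem:order}. By \eqref{eq:tent} we have $\int_{I_j}f'(\U_\infty)\,ds=\Ham_{a_j}$, so the second follows from the conservation of $\Ham$. Approximating the indicator function of $(s,E)$ by nondecreasing functions in \eqref{eq:mono}, we see that $\int_s^Ef'(\U(t,\sigma))\,d\sigma$ is nondecreasing in $t$. Its limit is at most $\sum_{a_j>0}\Ham_{a_j}$. The choice $t=0$ and $s=\mu_0((-\infty,x])$ gives the inequality.

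Finally, $a_j\to0$ if the sequence is infinite. The last assertion then follows from (ii) and (iv) by letting $N(t)$ increase sufficiently slowly.
\end{proof}

As an application we obtain the asymptotic stability of the peakons in the whole energy space. Negative heights are treated by reflection.

\begin{corollary}
Assume \eqref{eq:f} and \eqref{eq:g}. Given $a>0$ and $\epsi>0$, there is $\delta>0$ such that, if $\norm{u_0-ae^{-\abs{\dott}}}_{H^1}\le\delta$ and $\mu_0=(u_0^2+u_{0,x}^2)\,dx$, then $\abs{a_1-a}\le\epsi$, $E-2a_1^2\le\epsi$, and
\begin{equation*}
\lim_{t\to\infty}\big\Vert u(t)-a_1e^{-\abs{\dott-x_1(t)}}\big\Vert_{H^1(\abs x>\epsi t)}=0.
\end{equation*}
\end{corollary}

\begin{proof}
We have $\Ham_b=2b^2\bar c(b)$, where $\bar c(b)=\int_0^1f'(b\sqrt\sigma)\,d\sigma$ is strictly increasing and $\bar c(0)=0$. As $\delta\to0$, we have $E\to2a^2$ and $\Ham(u_0,\mu_0)\to2a^2\bar c(a)>0$. By (v), there is a largest positive height $b$ among the $a_j$, and
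\begin{equation*}
\Ham(u_0,\mu_0)\le E\bar c(b),\qquad 2b^2\le E.
\end{equation*}
Hence $b\to a$ and $E-2b^2\to0$. For small $\delta$ it follows that $b=a_1$ and that $\abs{f'(a_j)}<\epsi$ for $j>1$. It remains to apply (iv) with $N=1$.
\end{proof}

\begin{remark}\label{rem:deg}
Apart from Theorem~\ref{th:HR}, we have only used that $f''(v)>0$ for $v\ne0$. Thus Theorem~\ref{th:main} also holds for every global solution of \eqref{eq:sys} in $\G$, of class $C^1$ in $B$, when $f'(u)=u^p$ with $p$ odd. If $f''(0)=0$, then $(u,\mu)=(0,\delta_0)$ is a stationary solution, so the term $E_0$ cannot be omitted in that case.
\end{remark}

\section{Wave breaking for the hyperelastic rod}\label{sec:rod}

We turn to \eqref{eq:rod}, which we write as
\begin{equation*}
u_t+\gamma uu_x+P_x=0,\qquad P=\tfrac12e^{-\abs\dott}*\big(\tfrac{3-\gamma}2u^2+\tfrac\gamma2u_x^2\big).
\end{equation*}
For $u_0\in H^\ell(\Real)$ with $\ell>\frac32$, there is a unique maximal solution in $C([0,T^*),H^\ell)\cap C^1([0,T^*),H^{\ell-1})$. We will use the following criterion.

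\begin{theorem}[Brandolese \cite{Bra}]\label{th:Bra}
Let $1\le\gamma\le4$ and $\beta_\gamma=\frac12\big\vert\sqrt{12/\gamma-3}-1\big\vert$. If $u_0'(x_0)<-\beta_\gamma\abs{u_0(x_0)}$ at some point $x_0$, then $T^*<\infty$.
\end{theorem}

Note that $\beta_\gamma<1$ for $1<\gamma\le4$. The front of a global solution must therefore decay more slowly than $e^{-x}$. We will show that the front advances at a positive speed, and that this forces it to decay almost like $e^{-x}$.

The energy density $\rho=u^2+u_x^2$ satisfies
\begin{equation}\label{eq:rho}
\rho_t+q_x=0,\qquad q=\gamma u\rho+2Pu-u^3,
\end{equation}
and we write $E=\int\rho\,dx$. The Hamiltonian density is $h=u(u^2+\gamma u_x^2)$, and we denote its positive part by $h_+$.

\begin{lemma}\label{lem:hplus}
Let $1\le\gamma\le4$, and let $u$ be a global solution such that, for every $t$, the set $\{u(t,\dott)>0\}$ is empty or an interval unbounded above. If $\varphi(x)$ is nonnegative, nondecreasing, bounded, and Lipschitz, then
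\begin{equation}\label{eq:hplus}
\Big[\int_\Real\varphi h_+\,dx\Big]_{t=0}^{T}\ge\frac1{16}\int_0^T\!\!\int_{u>0}\varphi'u^2\rho\,dx\,dt.
\end{equation}
\end{lemma}

\begin{proof}
Along the characteristics $y_t=\gamma u(t,y)$, the derivative $D_t$ satisfies $D_tu=-P_x$ and $D_tu_x=\frac{3-\gamma}2u^2-\frac\gamma2u_x^2-P$. A direct computation gives
\begin{equation*}
D_th+\gamma u_xh=-(J-\gamma uh)_x,
\end{equation*}
where
\begin{equation*}
J=\big(P+P_x+\tfrac\gamma2u^2\big)\big(P-P_x+\tfrac\gamma2u^2\big)+\gamma^2u^2u_x^2.
\end{equation*}
The function $J-\gamma uh$ does not contain $u_x$. It is $C^1$ in $x$ and vanishes at infinity.

From $u_x^2\ge uu_x-\frac14u^2$ and an integration by parts we get
\begin{align*}
(P+P_x)(x)&=\int_x^\infty e^{x-z}\big(\tfrac{3-\gamma}2u^2+\tfrac\gamma2u_x^2\big)(z)\,dz\\
&\ge-\tfrac\gamma4u(x)^2+\tfrac{12-3\gamma}8\int_x^\infty e^{x-z}u(z)^2\,dz\ge-\tfrac\gamma4u(x)^2.
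\end{align*}
The same bound holds for $P-P_x$. Hence $J\ge\frac1{16}u^2\rho$.

Since $h$ has the sign of $u$, the time derivative of $h_+(t,y)y_\xi$ is almost everywhere equal to $-(J-\gamma uh)_x(t,y)y_\xi$ where $u>0$, and to zero elsewhere. Therefore, for almost every $t$,
\begin{equation*}
\frac d{dt}\int_\Real\varphi h_+\,dx=\int_{u>0}\big(\varphi'\gamma uh-\varphi(J-\gamma uh)_x\big)\,dx\ge\int_{u>0}\varphi'J\,dx.
\end{equation*}
In the last step we integrated by parts. If $\{u>0\}$ has a finite left end point, then $u$ vanishes there, and the boundary term is $\varphi J\ge0$.
\end{proof}

\begin{theorem}\label{th:break}
Let $1<\gamma\le4$ and $\ell>\frac32$. Then $T^*<\infty$ for every nonzero $u_0\in H^\ell(\Real)$.
\end{theorem}

\begin{proof}
Assume that $T^*=\infty$. Theorem~\ref{th:Bra}, applied at each time, gives $u_x\ge-\beta_\gamma\abs u$ everywhere. Hence
\begin{equation}\label{eq:slow}
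u(t,x+L)\ge u(t,x)e^{-\beta_\gamma L}\qquad\text{if }u(t,x)>0\text{ and }L\ge0,
\end{equation}
and Lemma~\ref{lem:hplus} applies. By a translation and the symmetry $u(t,x)\mapsto-u(t,-x)$, we may assume that $u_0(0)>0$. Then $A=\int_0^\infty h_+(0,x)\,dx>0$. Letting $\varphi$ tend to the indicator function of $(0,\infty)$ in \eqref{eq:hplus}, we obtain
\begin{equation}\label{eq:A}
\int_0^\infty h_+(t,x)\,dx\ge A\qquad\text{for all }t\ge0.
\end{equation}
Fix $\lambda\in(\beta_\gamma,1)$. Below, $C$ denotes constants that depend only on $\gamma$, $\lambda$, $A$, and $E$.

\textit{Step 1: The front advances.} Let $0<\eta\le A/(2\gamma E)$ and $\Sigma=\{(t,x):u(t,x)\ge\eta\}$. The part of $\Sigma$ with $t\le T$ is compact. Since $h_+\le\gamma u_+\rho$, the set where $u<\eta$ contributes at most $A/2$ to \eqref{eq:A}. Thus $\Sigma$ contains a point with $x>0$ at every time. Let $R>0$ be the largest $x$ in $\Sigma\cap\{t\le T\}$. For $t\le T$ we have $\int_0^Rh_+\,dx\ge A/2$, and by the Cauchy--Schwarz inequality
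\begin{equation*}
\int_0^Ru_+^2\rho\,dx\ge\frac{A^2}{4\gamma^2E}.
\end{equation*}
We use \eqref{eq:hplus} with $\varphi=\min(x_+,R)$. Its left-hand side is at most $R\gamma E^{3/2}$, so that
\begin{equation*}
R\ge4\sigma T,\qquad\sigma=\frac{A^2}{256\gamma^3E^{5/2}}.
\end{equation*}
It is essential that $\sigma$ does not depend on $\eta$.

Let $(t_n,x_n)$ maximize $x-2\sigma t$ over $\Sigma\cap\{t\le n\}$, and let $d_n$ be the maximum. Then $d_n\ge2\sigma n$, and hence $t_n\to\infty$. By the choice of $d_n$ and \eqref{eq:slow},
\begin{equation}\label{eq:small}
0<u(t,x)<\eta\qquad\text{for }x>d_n+2\sigma t,\quad0\le t\le t_n.
\end{equation}

\textit{Step 2: The energy ahead of the front decays exponentially.} We use a weighted energy in the manner of Martel and Merle \cite{MM}, see also \cite{Mol}. Let $\psi(x)=(1+e^{-\lambda x})^{-1}$. Then $\psi'(x)\le e^{\lambda x}$ and $\abs{\psi''}\le\lambda\psi'$, so $e^{-\abs\dott}*\psi'\le C\psi'$. Fix $\tau\in[0,t_n]$ and $L\ge0$, and set
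\begin{equation*}
\Psi(t,x)=\psi\big(x-d_n-L-\sigma(\tau+t)\big),\qquad0\le t\le\tau.
\end{equation*}
By \eqref{eq:rho},
\begin{equation*}
\frac d{dt}\int_\Real\Psi\rho\,dx=\int_\Real\Psi_x(q-\sigma\rho)\,dx,\qquad\abs q\le C\abs u\big(\rho+e^{-\abs\dott}*\rho\big).
\end{equation*}
By \eqref{eq:small}, the integral of $\Psi_x\abs q$ over $x>d_n+2\sigma t$ is at most $C\eta\int\Psi_x\rho\,dx$. We now fix $\eta$ so small that this is at most $\sigma\int\Psi_x\rho\,dx$, and that $\gamma\eta\le\sigma$. For $x\le d_n+2\sigma t$ we have $\Psi_x\le e^{-\lambda(L+\sigma(\tau-t))}$, while $\int\abs q\,dx\le C$. Integrating in time, we get
\begin{equation}\label{eq:tail}
\int_{d_n+2\sigma\tau+L}^\infty\rho(\tau,x)\,dx\le Ce^{-\lambda L}+\epsi_n,
\end{equation}
where $\epsi_n=2\int\psi(x-d_n)\rho(0,x)\,dx\to0$. If $C\ge E$, then \eqref{eq:tail} also holds for $L<0$. We have $u(x)^2\le\int_x^\infty\rho$ and
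\begin{equation*}
\abs{P_x(x)}\le C\int_0^\infty e^{-z}\int_{x-z}^\infty\rho\,dx'\,dz.
\end{equation*}
Since $\lambda<1$, it follows that
\begin{equation}\label{eq:point}
\big(u^2+\abs{P_x}\big)(\tau,d_n+2\sigma\tau+L)\le C(e^{-\lambda L}+\epsi_n).
\end{equation}

\textit{Step 3: Conclusion.} Fix $L>0$, and let $y(t)$ be the characteristic with $y(t_n)=x_n+L$. By \eqref{eq:small}, its speed is at most $\sigma$ as long as it lies to the right of the line $x=d_n+2\sigma t$. Following it backward in time, we find
\begin{equation*}
y(t)\ge d_n+2\sigma t+L+\sigma(t_n-t),\qquad0\le t\le t_n.
\end{equation*}
We integrate $D_tu=-P_x$ over $[t_n-T,t_n]$ and use \eqref{eq:point}. This gives
\begin{equation*}
u(t_n,x_n+L)\le C(e^{-\lambda\sigma T}+\epsi_n)^{1/2}+Ce^{-\lambda L}+CT\epsi_n.
\end{equation*}
By \eqref{eq:slow}, the left-hand side is at least $\eta e^{-\beta_\gamma L}$. Letting $n\to\infty$ and then $T\to\infty$, we obtain $\eta e^{-\beta_\gamma L}\le Ce^{-\lambda L}$ for all $L>0$. This is impossible because $\lambda>\beta_\gamma$.
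\end{proof}

The bound $\gamma>1$ is sharp. For $\gamma<1$ the smooth solitary waves are global solutions, and for $\gamma=1$ all smooth data with $m\ge0$ give global solutions \cite{CE2}.

\end{document}
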